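\documentclass[aps,onecolumn,amsmath,amssymb]{revtex4}
\begin{document}

\title{Linear sigma model at finite temperature:\\
an exact gap inequality and bounds on the critical exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The chiral transition of the $O(N)$ linear sigma model is studied without
any truncation, for every $N\ge2$ and every quartic coupling. The model is
regularised on a spatial lattice, and its gradient term carries a form
factor which may be arbitrarily close to unity. We show that the gap
equation of the large--$N$ approximation holds in the full theory as an
inequality. At all temperatures, a pion mass $M_\pi$ raises the squared
order parameter by at most a constant times $M_\pi$, up to logarithms. On
the critical isotherm this gives $\delta\le5$, to be compared with
$\delta=5$ at $N=\infty$ and the measured $\delta\approx4.82$ at $N=4$. In
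the broken phase we also prove a lower bound of order $M_\pi$, so the
Goldstone singularity has exponent exactly $1/2$ throughout that phase. In
the chiral limit, the order parameter and the entropy are H\"older
continuous in the temperature with every exponent below $1/5$. The
first--order transition of the Hartree approximation is therefore an
artefact. The proof combines the Lee--Yang theorem with the infrared bound,
one momentum scale at a time. The upper bounds need the form factor, and do
not cover a purely nearest--neighbour gradient term.
\end{abstract}

\maketitle
\tableofcontents

\section{Chiral symmetry restoration in the full theory}

\subsection{Overview}

The linear sigma model is the simplest field theory in which chiral
symmetry is broken in the vacuum and restored by heating. Perturbation
theory fails near the transition, so the model is usually treated by
summing selected graphs. The outcome depends on the selection.

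This was shown clearly by Petropoulos \cite{Pet}, who used the
Cornwall--Jackiw--Tomboulis (CJT) method \cite{CJT}. In the Hartree
approximation the order parameter jumps, and the pions of the broken phase
are massive. In the large--$N$ approximation the order parameter vanishes
continuously, and the pions are massless. A partial inclusion of the sunset
graphs improves the pion mass at low temperature, but leaves the transition
undecided.

Let $\phi$ be the order parameter in the presence of a symmetry breaking
source $\varepsilon$, and let $\phi_0$ be its chiral limit. The large--$N$
gap equation of Ref.~\cite{Pet} is
$M_\pi^2=m^2+\lambda\phi^2/6+2\lambda F_\beta(M_\pi)/3$, where the thermal
tadpole is $F_\beta(M)=T^2/12-TM/4\pi+\dots$. For $T\le T_c$ it implies
\begin{equation}
\phi^2-\phi_0^2\simeq\frac{T}{\pi}\,M_\pi\qquad(M_\pi\to0)~.
\label{largeN}
\end{equation}
Since $M_\pi^2=\varepsilon/\phi$, this relation contains both the critical
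isotherm $\phi\propto\varepsilon^{1/5}$ and the Goldstone singularity
$\phi-\phi_0\propto\varepsilon^{1/2}$. Our aim is to prove a version of
Eq.~(\ref{largeN}) at finite $N$, with all thermal and quantum fluctuations
included.

In the rest of this section we define the model, state the results, and
recall the two theorems on which they rest. In Section~\ref{Sec:pot} we
rewrite the effective potential with the pion mass as the variable. The gap
inequality is derived in Section~\ref{Sec:gap} and applied to the chiral
limit in Section~\ref{Sec:chiral}. Earlier work is discussed in
Section~\ref{Sec:others}, and Section~\ref{Sec:sum} gives our conclusions.
Some technical steps are placed in two appendices.

\subsection{The regularised model}

Space is a periodic cubic lattice with unit spacing and $V=L^3$ sites, $L$
even. Imaginary time is continuous, with period $\beta=1/T$. The field is
$\Phi=(\sigma,\pi_1,\dots,\pi_{N-1})$ with $N\ge2$, and the action is
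\begin{equation}
S=\int_0^\beta d\tau\Big\{\sum_x\Big[\frac12\dot\Phi_x^2
+\frac{m^2}{2}\Phi_x^2+\frac{\lambda}{24}(\Phi_x^2)^2
-\varepsilon\sigma_x\Big]+\frac12(\Phi,K\Phi)\Big\}~.
\label{action}
\end{equation}
Here $\lambda>0$ and $m^2\in\mathbb R$ are arbitrary. Let $\Delta$ be the
lattice Laplacian, so that $-\Delta$ has symbol
$\hat k^2=4\sum_i\sin^2(k_i/2)$. We take
\begin{equation}
K=-\Delta+\sum_{n\ge1}\gamma_n(1-R_{\mu_n})~,\qquad
R_\mu=\frac{\mu^2}{\mu^2-\Delta}~,\qquad
\mu_n=2^{-n}~,\qquad \gamma_n=\frac{\kappa}{n^2}\,\mu_n^{2+\zeta}~,
\label{K}
\end{equation}
with any $0<\kappa\le1$ and $\zeta\ge0$. In momentum space,
\begin{equation}
K(k)=\hat k^2\Big[1+\sum_n\frac{\gamma_n}{\mu_n^2+\hat k^2}\Big]~.
\end{equation}
The bracket is a continuous form factor with values between $1$ and
$1+2\kappa$. The bare propagator therefore has the usual form at low
momentum.

In position space the couplings $J_{xy}=-K_{xy}$, $x\ne y$, are positive.
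They have a weak power--law tail with a finite second moment, and such a
tail is expected to leave the universality class unchanged \cite{Sak}. The
values quoted in the abstract are those for $\zeta=0$. Larger $\zeta$ gives
a faster decay.

We shall also use auxiliary models of the form (\ref{action}). In these,
$m^2$ is shifted by at most one, and the sum in Eq.~(\ref{K}) is replaced
by another combination of the operators $1-R_\mu$, with non--negative
weights of total at most two. We call such models \emph{admissible}.

The pressure is the limit $p(T,\varepsilon)$ of $p_L=(T/V)\ln Z$. Since $K$
is non--negative and bounded, comparison with uncoupled oscillators gives
\begin{equation}
-C\le p_L\le C(1+|\varepsilon|^{4/3})~,
\label{growth}
\end{equation}
and shows that $p\to\infty$ as $\varepsilon\to\infty$. The function
$\beta p_L$ is convex in $(\beta,\beta\varepsilon)$, so it converges
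locally uniformly along a subsequence of volumes. Our statements hold for
every such limit, and we pass to further subsequences without comment.

Throughout, $T$ lies in an arbitrary compact interval
$I\subset(0,\infty)$. The positive constants $C,c$ depend only on $I$, $N$,
$m^2$, $\lambda$, $\kappa$ and $\zeta$.

\subsection{The results}

For $\varepsilon>0$ we define
\begin{equation}
\phi=\frac{\partial p}{\partial\varepsilon}=\langle\sigma\rangle~,\qquad
\phi_0(T)=\lim_{\varepsilon\downarrow0}\phi~,\qquad
M_\pi^2=\frac{\varepsilon}{\phi}~.
\end{equation}
By the chiral Ward identity, $M_\pi^2$ is the exact inverse pion propagator
at zero frequency and momentum. It is the quantity which the effective pion
mass of the CJT method approximates. We also put
\begin{equation}
s=\frac1{2+\zeta}~,\qquad \delta_*=5+2\zeta~.
\end{equation}

\medskip\noindent\textbf{(A) Gap inequality.}
\emph{For all $T\in I$ and all $\varepsilon>0$ with $M_\pi\le1$,}
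\begin{equation}
0\le\phi^2-\phi_0^2\le C\,M_\pi^{2s}\,\ln^5(e/M_\pi)~.
\label{A}
\end{equation}
\emph{Where $\phi_0=0$, the power $5$ of the logarithm can be replaced by
$2s$.}

\medskip\noindent\textbf{(B) Lower bound.}
\emph{In the same range, and also for $\kappa=0$,}
\begin{equation}
\phi^2-\phi_0^2\ge c\,\phi_0^4\,M_\pi~.
\label{B}
\end{equation}

\noindent\textbf{(C) Chiral limit.}
\emph{The entropy density $\partial p(T,0)/\partial T$ exists at every
$T>0$. Both it and $\phi_0(T)$ are H\"older continuous on $I$ with every
exponent smaller than $1/\delta_*$.}

\medskip
For $\zeta=0$, statement (A) is Eq.~(\ref{largeN}) as an inequality, up to
the constant and the logarithm. Eliminating $M_\pi$ from (A) and (B) then
gives, for small $\varepsilon$,
\begin{align}
\phi&\le C\,\varepsilon^{1/5}\ln^{2/5}(1/\varepsilon)
&&\text{if }\phi_0=0~,\label{iso}\\
c_T\,\varepsilon^{1/2}\le\phi-\phi_0&\le
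C_T\,\varepsilon^{1/2}\ln^5(1/\varepsilon)
&&\text{if }\phi_0>0~.\label{gold}
\end{align}
By (C), the first case includes the transition temperature.

\subsection{Zeros of the partition function}

Our first input is the Lee--Yang theorem for vector fields. It was recently
proved for all $N$ by Liu \cite{Liu} for spins of unit length, and by Sun
\cite{Sun} for general radial measures. We use the following case of
Theorem~1 of Ref.~\cite{Sun}. Take finitely many variables
$\Phi_i\in\mathbb R^N$ with weight
\begin{equation}
\exp\Big[\sum_{i<j}J_{ij}\,\Phi_i\cdot\Phi_j
-\sum_i\big(a(\Phi_i^2)^2+b\,\Phi_i^2-h\sigma_i\big)\Big]~,
\qquad J_{ij}\ge0,\quad a>0,\quad b\in\mathbb R~.
\end{equation}
Then the partition function has no zeros for $\mathrm{Re}\,h\ne0$. The
theorem assumes this property for a single site, where it is known
\cite{Koz}.

An admissible model takes this form when imaginary time is cut into slices.
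The sliced partition functions converge to $Z$ locally uniformly in
$\varepsilon$ \cite{Simon}. By Hurwitz's theorem, the zeros of $Z$ are
therefore imaginary. By Eq.~(\ref{growth}), $Z$ is an entire function of
$\varepsilon^2$ of order less than one. Hence
\begin{equation}
Z(\varepsilon)=Z(0)\prod_j\Big(1+\frac{\varepsilon^2}{t_j^2}\Big)~,\qquad
\phi_L(\varepsilon)=\frac{2T}{V}\sum_j
\frac{\varepsilon}{\varepsilon^2+t_j^2}~,
\end{equation}
with $t_j>0$. Two consequences pass to the limit $L\to\infty$.

\begin{itemize}
\item[(i)] $\phi(\varepsilon)$ is analytic, with positive real part, for
$\mathrm{Re}\,\varepsilon>0$. This follows from Vitali's theorem, since
$\phi$ is not identically zero.
\item[(ii)] $\varepsilon/\phi$ is a concave increasing function of
$z=\varepsilon^2$. Indeed, $f(z)=\sum_j(z+t_j^2)^{-1}$ satisfies
$2f'^2\le ff''$ by the Cauchy--Schwarz inequality, so $1/f$ is concave.
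\end{itemize}

\subsection{The infrared bound}

Our second input is Gaussian domination for reflection positive couplings
\cite{FSS,FILS}. Let $G(\omega,k)$ be the full Matsubara propagator of any
one field component. For every real $\varepsilon$,
\begin{equation}
G(\omega,k)\le\frac1{\omega^2+K(k)}~,\qquad(\omega,k)\ne(0,0)~.
\label{IR}
\end{equation}
As usual, this is obtained with an even number of time slices and then
carried to continuous time \cite{DLP,KKK}.

We must check that $R_\mu$ is reflection positive. Let $\vartheta$ be the
reflection $x_1\to1-x_1$, and let $1\le x_1,y_1\le L/2$. After a Fourier
transform along the reflection plane, $R_\mu(x,\vartheta y)$ is a positive
multiple of $\cosh[E(L/2+1-x_1-y_1)]$ with $E>0$. This is a sum of two
positive kernels of rank one. Thus Eq.~(\ref{IR}) holds in every admissible
model.

\section{The effective potential}\label{Sec:pot}

\subsection{The pion mass as the variable}

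Consider any admissible model at a fixed temperature, and write
$u=\varepsilon/\phi$. Convexity and Eq.~(\ref{growth}) give
$\phi\le C(1+\varepsilon^{1/3})$, so $u\to\infty$ as
$\varepsilon\to\infty$. By (ii), $u$ then increases with $z=\varepsilon^2$
with strictly positive derivative, starting from a value $u_0\ge0$. Let
$z(u)$ be the inverse function, set equal to zero for $u\le u_0$. Define
\begin{equation}
Y(u)=\frac{z(u)}{u^2}~,\qquad\text{so that}\qquad Y(M_\pi^2)=\phi^2~.
\end{equation}
The function $Y$ is non--decreasing, $Y(0^+)=\phi_0^2$, and $Y(u)\le C$ for
$u\le2$. Property (ii) becomes
\begin{equation}
u^2\,Y(u)\ \text{is convex on }(0,\infty)~.
\label{convex}
\end{equation}

We now introduce
\begin{equation}
P(u)=\sup_{\varepsilon\ge0}\Big[p(\varepsilon)
-\frac{\varepsilon^2}{2u}\Big]~,\qquad P(0)=p(0)~.
\end{equation}
This is the Legendre transform of the usual effective potential with
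respect to $\phi^2/2$. The supremum is attained at $\varepsilon^2=z(u)$, so
$P'=Y/2$. The running average of $Y$ is therefore
\begin{equation}
A(u)\equiv\frac1u\int_0^uY(v)\,dv=\frac2u\,\big[P(u)-P(0)\big]~.
\label{avg}
\end{equation}

\subsection{The mean field approximation at a single scale}

Let $S^a$ and $S^b$ be admissible actions related by
\begin{equation}
S^b=S^a-\frac y2\int_0^\beta d\tau\,(\Phi,R_\mu\Phi)~,
\qquad 0<y,\mu\le1~.
\end{equation}
This adds $y(1-R_\mu)$ to the gradient term and lowers $m^2$ by $y$. We
show that, for all $u\ge0$,
\begin{equation}
0\le P^b(u)-P^a(u+y)\le C_0\,\frac{y\mu^2}{\sqrt{\mu^2+y}}~.
\label{MF}
\end{equation}

Let $\bar\Phi$ be the average of the field over space and imaginary time,
and put $S^{\rm mf}=S^a-\frac12y\beta V\bar\Phi^2$. The last term is
generated by a constant Gaussian source $\eta\in\mathbb R^N$ of variance
$y/\beta V$. Laplace's method applies because of Eq.~(\ref{growth}).
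Together with $O(N)$ symmetry it gives, for $\varepsilon\ge0$,
\begin{equation}
p^{\rm mf}(\varepsilon)
=\sup_\eta\Big[p^a(|\varepsilon e_1+\eta|)-\frac{\eta^2}{2y}\Big]
=\sup_{w\ge0}\Big[p^a(w)-\frac{(w-\varepsilon)^2}{2y}\Big]~,
\label{HS}
\end{equation}
where $e_1$ is the $\sigma$ direction. Subtracting $\varepsilon^2/2u$ and
maximising over $\varepsilon$, we find $P^{\rm mf}(u)=P^a(u+y)$.

Since $R_\mu(0)=1$ and $R_\mu(k)>0$, the difference $S^{\rm mf}-S^b$ is a
positive quadratic form in the modes $(\omega,k)\ne(0,0)$. Thus
$p^b\ge p^{\rm mf}$. In the other direction, Jensen's inequality gives
$\ln Z^b-\ln Z^{\rm mf}\le\langle S^{\rm mf}-S^b\rangle_b$. We apply
Eq.~(\ref{IR}) and use $T\sum_{\omega\ne0}\omega^{-2}=1/(12T)$, to obtain
\begin{equation}
0\le p^b(\varepsilon)-p^{\rm mf}(\varepsilon)\le
\frac{Ny}{2}\int\frac{d^3k}{(2\pi)^3}\,R_\mu(k)
\Big[\frac{T}{K^b(k)}+\frac1{12T}\Big]~.
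\end{equation}
Now $K^b(k)\ge\hat k^2+y[1-R_\mu(k)]$, and so
\begin{equation}
\frac{R_\mu(k)}{K^b(k)}\le
\frac{\mu^2}{\hat k^2(\hat k^2+\mu^2+y)}~.
\end{equation}
The integral of this is at most $C\mu^2/\sqrt{\mu^2+y}$. The integral of
$R_\mu(k)$ is at most $C\mu^2$, which obeys the same bound. The estimate is
uniform in $\varepsilon$, and Eq.~(\ref{MF}) follows.

\subsection{Low and high temperatures}

It is known that models of this kind have a transition
\cite{DLP,PK,KKK}. We recall the reason, since it connects with the Hartree
approximation. Set $\varepsilon=0$.

The partition function is unchanged by a constant shift of $\sigma$. By
Jensen's inequality, the mean second derivative of the action under this
shift is non--negative:
\begin{equation}
m^2+\frac{\lambda(N+2)}{6N}\,\langle\Phi_x^2\rangle\ge0~.
\end{equation}
By Eq.~(\ref{IR}),
$\langle\Phi_x^2\rangle\le\langle\bar\Phi^2\rangle+NF(T)+o(1)$, where
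$F(T)=T\sum_\omega\int d^3k\,(2\pi)^{-3}[\omega^2+K(k)]^{-1}$ is the
massless tadpole. Jensen's inequality and Eq.~(\ref{HS}) give
$\limsup_L\langle\bar\Phi^2\rangle\le A(y)$ for all $y>0$. Letting
$y\to0$, we obtain
\begin{equation}
\phi_0^2\ge N\Big[-\frac{6m^2}{(N+2)\lambda}-F(T)\Big]~.
\end{equation}
For $N=4$ the symmetry is thus broken whenever $m^2+\lambda F(T)<0$. This
is the region below the lower spinodal temperature of the Hartree
approximation \cite{Pet}, with the same regulator.

At high temperature the Gibbs state is unique \cite{KP}, and $\phi_0=0$. We
denote by $T_c>0$ any boundary point of the set of temperatures with
$\phi_0>0$.

\section{The gap inequality for $\varepsilon\ne0$}\label{Sec:gap}

\subsection{Introduction}

Property (\ref{convex}) gives little control of $Y$ near $u=0$, because of
the factor $u^2$. The idea is to remove one term from the sum in
Eq.~(\ref{K}). The remaining model still obeys the Lee--Yang theorem. By
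Eq.~(\ref{MF}), its function $Y$ is nearly ours, translated by $\gamma_n$.
The singular point $u=0$ is thereby moved to a place where convexity and
analyticity can be used.

Let $S_n=S+\frac12\gamma_n\int d\tau\,(\Phi,R_{\mu_n}\Phi)$ for $n\ge1$.
This model is admissible. Denote by $Y_n(u)$ its function $Y$ evaluated at
$u+\gamma_n$, and by $A_n(u)$ the average of $Y_n$ over $[0,u]$. Functions
without an index refer to the original model. Eqs.~(\ref{avg}) and
(\ref{MF}) give
\begin{equation}
|A(u)-A_n(u)|\le C\,\frac{\gamma_n\mu_n}{u}\qquad(u>0)~.
\label{close}
\end{equation}
We shall estimate
\begin{equation}
a_n=A(\gamma_n)-\phi_0^2~,
\end{equation}
which is a bounded sequence decreasing to zero. Note that
$4\le\gamma_n/\gamma_{n+1}\le Q/2$, where $Q=2^{5+\zeta}$.

Three inequalities will be used. First, $(1+u/\gamma_n)^2Y_n(u)$ is convex
by Eq.~(\ref{convex}), so it lies below its chord on $[0,\gamma_n]$. Hence
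\begin{equation}
Y_n(u)-Y_n(0)\le\frac{4u}{\gamma_n}\,Y_n(\gamma_n)
\qquad(0\le u\le\gamma_n)~.
\label{chord}
\end{equation}
Second, $Y_n$ is non--negative and non--decreasing. For $n\ge2$ this gives
\begin{equation}
Y_n(\gamma_n)\le\frac43A_n(\gamma_{n-1})
\le\frac43(\phi_0^2+a_{n-1})+C\mu_n~.
\label{top}
\end{equation}
Third, $A_k(\gamma_n)-A_k(\gamma_{n+1})\le Y_k(\gamma_n)-Y_k(0)$. For
$k\le n$, Eq.~(\ref{close}) then gives
\begin{equation}
a_n-a_{n+1}\le Y_k(\gamma_n)-Y_k(0)+C\,Q^{\,n-k}\mu_n~.
\label{step}
\end{equation}

\subsection{The critical region}

We first prove that there is a constant $B$, uniform in $T\in I$, such that
\begin{equation}
a_n\le\phi_0^2+B\mu_n\qquad\text{for all }n\ge1~.
\label{crit}
\end{equation}
Insert Eqs.~(\ref{chord}) and (\ref{top}) into Eq.~(\ref{step}), with
$k=n-d\ge2$. Since $\gamma_n/\gamma_k\le4^{-d}$,
\begin{equation}
a_n-a_{n+1}\le C\,4^{-d}(\phi_0^2+a_{n-d-1})+C\,Q^d\mu_n~.
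\label{rec}
\end{equation}
Define $r\in(0,1)$ by $Q^r=\sqrt2$. Fix an integer $D\ge0$, and let
$n\ge D+2$. We apply Eq.~(\ref{rec}) at the index $n+j$ with
$d=D+\lfloor rj\rfloor$, and sum over $j\ge0$. The left side adds up to
$a_n$. On the right, $a_{n+j-d-1}\le a_{n-D-1}$, and the series
$\sum_j4^{-\lfloor rj\rfloor}$ and $\sum_jQ^{rj}2^{-j}$ converge. Therefore
\begin{equation}
a_n\le C_14^{-D}(\phi_0^2+a_{n-D-1})+C_1Q^D\mu_n~,
\end{equation}
with $C_1$ independent of $D$.

Choose $D$ such that $C_14^{-D}\le2^{-D-2}$. Then choose $B\ge2C_1Q^D$ so
large that Eq.~(\ref{crit}) holds for $n\le D+1$. For larger $n$, induction
gives
\begin{equation}
a_n\le2^{-D-2}\big(2\phi_0^2+2^{D+1}B\mu_n\big)+\frac B2\mu_n
\le\phi_0^2+B\mu_n~.
\end{equation}
This proves Eq.~(\ref{crit}). It gives $a_n\le C\mu_n$ at all scales where
$\mu_n$ is not small compared with $\phi_0^2$.

\subsection{The Goldstone region}

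Suppose now that $\phi_0>0$. Let $n_0$ be the least $n\ge2$ with
$\mu_n\le\theta\phi_0^2$, where $\theta$ is a small constant. Then
$\phi_0^2\le C\mu_{n_0}$. This follows from minimality if $n_0>2$, and from
$\phi_0\le C$ otherwise.

We fix $\theta$ so small that, for all $n\ge n_0$, Eqs.~(\ref{top}) and
(\ref{crit}) give $Y_n(\gamma_n)\le3\phi_0^2$, and Eq.~(\ref{close}) gives
$Y_n(\gamma_n/48)\ge A_n(\gamma_n/48)\ge\frac34\phi_0^2$. With
Eq.~(\ref{chord}) at $u=\gamma_n/48$, we get
\begin{equation}
\tfrac12\phi_0^2\le Y_n(0)\le Y_n(\gamma_n)\le3\phi_0^2
\qquad(n\ge n_0)~.
\label{flat}
\end{equation}

We next show that $Y_n$ is analytic near $u=0$. Let $\phi_n(\varepsilon)$
and $z_n(v)=v^2Y_n(v-\gamma_n)$ refer to the model $S_n$. By convexity and
Eq.~(\ref{flat}),
\begin{equation}
\gamma_nz_n'(\gamma_n)\le z_n(2\gamma_n)\le24\,z_n(\gamma_n)~.
\end{equation}
Put $\varepsilon_*=\sqrt{z_n(\gamma_n)}>0$, and define
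\begin{equation}
g(w)=\frac{\varepsilon}{\gamma_n\phi_n(\varepsilon)}-1
\qquad\text{at}\qquad\varepsilon=\varepsilon_*(1+w)~.
\end{equation}
Then $g(0)=0$ and
$g'(0)=2z_n(\gamma_n)/[\gamma_nz_n'(\gamma_n)]\ge1/12$. By (i) and the
Schwarz lemma, for $|w|\le1/2$,
\begin{equation}
\Big|\frac{\phi_n(\varepsilon)-\phi_n(\varepsilon_*)}
{\phi_n(\varepsilon)+\phi_n(\varepsilon_*)}\Big|
\le\Big|\frac{w}{2+w}\Big|\le\frac13~.
\end{equation}
On this disc, therefore,
$\frac12\le|\phi_n(\varepsilon)|/\phi_n(\varepsilon_*)\le2$ and $|g|\le4$.
By Appendix~\ref{App:an}, the equation $g(w)=u/\gamma_n$ has an analytic
solution in this disc for $|u|<\rho\gamma_n$, where $\rho<1$ is an absolute
constant. Since $Y_n(u)=\phi_n(\varepsilon)^2$, we conclude that
\begin{equation}
Y_n\ \text{is analytic and}\ |Y_n|\le12\phi_0^2\quad\text{for}\quad
|u|<\rho\gamma_n~,\quad n\ge n_0~.
\label{disc}
\end{equation}

We can now compare successive scales. The function
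\begin{equation}
F_n(x)=\frac1{\gamma_n}\int_0^{\rho\gamma_{n+1}x/4}
\big[Y_{n+1}(u)-Y_n(u)\big]\,du
\end{equation}
is analytic and bounded by $C$ for $|x|<4$. By Eq.~(\ref{close}), it is
bounded by $C2^{-n}$ on $[0,1]$. Appendix~\ref{App:an} then gives
$|F_n''|\le Cn^42^{-n}$ on $[0,1]$, that is,
\begin{equation}
|Y_{n+1}'(u)-Y_n'(u)|\le C\,n^4\frac{\mu_n}{\gamma_n}
\qquad(0\le u\le\rho\gamma_{n+1}/4)~.
\end{equation}
At the first scale, Cauchy's estimate and Eq.~(\ref{disc}) give
$|Y_{n_0}'|\le C\phi_0^2/\gamma_{n_0}\le C\mu_{n_0}/\gamma_{n_0}$ on
$[0,\rho\gamma_{n_0}/4]$. The ratio $\mu_n/\gamma_n$ at least doubles at
each step, so the last scale dominates the sum:
\begin{equation}
|Y_k'(u)|\le C\,k^4\frac{\mu_k}{\gamma_k}
\qquad(0\le u\le\rho\gamma_k/4,\ \ k\ge n_0)~.
\end{equation}

Fix an integer $q$ with $4^{-q}\le\rho/4$, and use Eq.~(\ref{step}) with
$k=n-q$. For $n\ge n_0+q$ it gives $a_n-a_{n+1}\le Cn^4\mu_n$. Summing, we
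find
\begin{equation}
a_n\le C\,n^4\mu_n~.
\label{final}
\end{equation}
For $n<n_0+q$ we have $\phi_0^2\le C\mu_n$, and Eq.~(\ref{final}) follows
from Eq.~(\ref{crit}). It thus holds for all $n$, with a constant
independent of $\phi_0$.

To obtain (A), let $u=M_\pi^2$. If $\gamma_1/2<u\le1$, the bound follows
from $Y\le C$. Otherwise choose $n$ with $\gamma_{n+1}<2u\le\gamma_n$. Then
\begin{equation}
Y(u)-\phi_0^2\le\frac1u\int_u^{2u}\big[Y(v)-\phi_0^2\big]dv\le2a_n~.
\end{equation}
Here $\mu_n=(n^2\gamma_n/\kappa)^s\le Cn^{2s}u^s$ and
$n\le C\ln(e/M_\pi)$. Since $2s\le1$, Eq.~(\ref{final}) gives
Eq.~(\ref{A}). If $\phi_0=0$ we use Eq.~(\ref{crit}) instead, and the
factor $n^4$ is absent. This proves (A).

\subsection{The lower bound}

To prove (B) we add a term to the interaction, instead of removing one. We
may assume $\phi_0>0$. Let $u=M_\pi^2\le1$, and take $S^a=S$ and $y=u$ in
Eq.~(\ref{MF}), evaluated at zero argument. This gives
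\begin{equation}
P(u)\ge p^b(0)-C_0\,\mu^2\sqrt u~.
\label{low1}
\end{equation}

We bound $p^b$ from below by using the original model, with a small source
$h>0$, as a trial state. Jensen's inequality gives
\begin{equation}
p_L^b(h)\ge p_L(h)+\frac u2\Big[\phi_L(h)^2
+\frac{N-1}{V}\sum_{k\ne0}R_\mu(k)\,\langle|\pi_k|^2\rangle\Big]~,
\end{equation}
where $\pi_k$ is a normalised equal--time Fourier mode of one pion field.
Bogoliubov's inequality for rotations in a $\sigma$--$\pi$ plane \cite{MW}
reads
\begin{equation}
\langle|\pi_k|^2\rangle\ge
\frac{T\phi_L^2}{K(k)\langle\Phi_x^2\rangle+h\phi_L}~.
\end{equation}
Here $\langle\Phi_x^2\rangle\le C$, by Eq.~(\ref{growth}) and the convexity
of $p_L$ in $m^2$. We let $L\to\infty$ and then $h\to0$. The region
$|k|\le\mu$ shows that $\int d^3k\,R_\mu(k)/K(k)\ge c\mu$. Hence
\begin{equation}
p^b(0)\ge p(0)+\frac u2\,\phi_0^2\,(1+c_2\mu)~.
\label{low2}
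\end{equation}
Eqs.~(\ref{avg}), (\ref{low1}) and (\ref{low2}) combine to give
\begin{equation}
Y(u)-\phi_0^2\ge A(u)-\phi_0^2\ge
c_2\phi_0^2\mu-\frac{2C_0\mu^2}{\sqrt u}~.
\end{equation}
We choose $\mu=c_2\phi_0^2\sqrt u/(4C_0)$, enlarging $C_0$ if necessary so
that $\mu\le1$. The right side becomes $c_2^2\phi_0^4\sqrt u/(8C_0)$, which
proves (B). We have not used $\kappa>0$.

\section{The chiral limit $\varepsilon=0$}\label{Sec:chiral}

\subsection{Removing the source}

Statement (A) is uniform in the temperature, so it controls the chiral
limit across the transition. We multiply Eq.~(\ref{A}) by $\phi^s$, and use
\begin{equation}
(\phi-\phi_0)^{2+s}\le(\phi^2-\phi_0^2)\,\phi^s~,\qquad
\frac{s}{2+s}=\frac1{\delta_*}~.
\end{equation}
For $\varepsilon\le1$ we have $M_\pi^2\ge c\,\varepsilon$. It follows that
\begin{equation}
0\le\phi-\phi_0\le\Omega(\varepsilon)\equiv
C\,\varepsilon^{1/\delta_*}\ln^3(e/\varepsilon)
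\qquad(T\in I,\ 0<\varepsilon\le1)~.
\end{equation}
If $M_\pi>1$ this holds trivially, since then $\phi<\varepsilon$.
Integrating the increasing function $\phi$ over $[0,\varepsilon]$ and
$[\varepsilon,2\varepsilon]$, we get for $\varepsilon\le1/2$
\begin{equation}
\Big|\phi_0-\frac{p(2\varepsilon)-p(\varepsilon)}{\varepsilon}\Big|
\le\Omega(2\varepsilon)~,\qquad
\big|p(0)-2p(\varepsilon)+p(2\varepsilon)\big|
\le\varepsilon\,\Omega(2\varepsilon)~.
\label{rich}
\end{equation}

\subsection{The order of the transition}

It remains to find how smooth the pressure is in $T$ when $\varepsilon$ is
small. We use a quantitative form of an argument of Lebowitz and Penrose
\cite{LP68}, which carries analyticity from large sources to small ones.

Enlarge $I$ slightly, and map the corresponding interval of $\beta$
linearly onto $[-1,1]$. Let $c_j(\varepsilon)$ be the Chebyshev
coefficients of $p$ in this variable. By (i) they are analytic for
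$\mathrm{Re}\,\varepsilon>0$. The Schwarz lemma gives
$|\phi|\le C/\mathrm{Re}\,\varepsilon$ on bounded parts of this
half--plane. Integrating from $\varepsilon=1$, we get the same bound for
$|p|$, and hence for $|c_j|$.

In Appendix~\ref{App:cl} we show that, for some $\varepsilon_1>1$ and all
$\varepsilon\in[\varepsilon_1,\varepsilon_1+2]$, the pressure is analytic
and bounded in a fixed complex neighbourhood of the $\beta$ interval. For
these sources, therefore, $|c_j|\le Ce^{-cj}$.

Now fix $0<\varepsilon\le1$, and consider $c_j(\varepsilon/2+w)$ on the
half--disc $\mathrm{Re}\,w>0$, $|w|<\varepsilon_1+2$. It is bounded by
$C/\varepsilon$ everywhere, and by $Ce^{-cj}$ on the slit
$[\varepsilon_1,\varepsilon_1+1]$. By Hopf's lemma, the harmonic measure of
the slit seen from $w=\varepsilon/2$ is at least $c\,\varepsilon$. The
maximum principle for $\ln|c_j|$ gives
\begin{equation}
|c_j(\varepsilon)|\le\frac C\varepsilon\,e^{-cj\varepsilon}~.
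\label{cheb}
\end{equation}
In particular, the pressure is analytic in $T$ at every small
$\varepsilon>0$. This is the crossover found numerically in
Ref.~\cite{Pet}.

Take $\varepsilon=(\ln n)^2/n$ with $n$ large. By Eq.~(\ref{cheb}),
$p(\varepsilon)$ and $p(2\varepsilon)$ differ from polynomials of degree
$n$ in $\beta$ by less than any power of $1/n$. Let $0<b<1/\delta_*$.
Eq.~(\ref{rich}) shows that polynomials of degree $n$ approximate $\phi_0$
with uniform error $O(n^{-b})$, and $p(0)$ with uniform error
$O(n^{-1-b})$.

Bernstein's inverse theorem \cite{DL} states that uniform approximation on
an interval with error $O(n^{-k-b})$, for an integer $k\ge0$ and $0<b<1$,
implies that the $k$th derivative exists and is H\"older continuous with
exponent $b$ on every compact subinterval of the interior. The cases $k=0$
and $k=1$ prove (C).

The transition is thus of second order. There is no latent heat, and
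\begin{equation}
\phi_0(T)\le C_b\,|T-T_c|^{\,b}\qquad\text{for every }b<1/\delta_*~.
\end{equation}

\section{Other approaches}\label{Sec:others}

\subsection{Self--consistent approximations}

The first--order transition of the Hartree approximation was already seen
by Baym and Grinstein \cite{BG}. Baacke and Michalski \cite{BM} found
numerically that the sunset graphs make the transition second order in the
2PPI scheme. Mark\'o, Reinosa and Sz\'ep \cite{MRS} reached the same
conclusion with the full two--loop CJT equations, but with mean field
exponents. The Goldstone theorem can be restored by modifying the
functional \cite{IRK}, or by imposing the Ward identity as a constraint
\cite{PT}. None of these schemes has an error estimate near $T_c$.

The accepted picture of the transition comes from universality
\cite{PW,RW} and from simulations, which give $\delta\approx4.82$ for $N=4$
\cite{EV}. The exponent $1/2$ in Eq.~(\ref{gold}) was predicted from spin
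wave theory and the renormalisation group \cite{PP,WZ}.

\subsection{Rigorous results}

For one component much is known. Continuity of the order parameter of the
three--dimensional Ising model was proved in Ref.~\cite{ADS}. Power--law
bounds were obtained very recently \cite{arm,LMX}. In particular, Li, Mei
and Xia \cite{LMX} show that $\delta=(5-\eta)/(1+\eta)$ if the exponent
$\eta$ exists. These proofs use graphical representations and correlation
inequalities which are not available for $N=4$.

For continuous symmetry, the divergence of the longitudinal susceptibility
was derived from correlation inequalities for small $N$ by Lebowitz and
Penrose \cite{LP75} and by Dunlop and Newman \cite{DN}. Statement (B) is a
bound of this kind, valid for all $N\ge2$. The main new result is the upper
bound (A). We know of no earlier power--law upper bound on the critical
isotherm of a three--dimensional $O(N)$ model at fixed $N\ge2$ whose
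couplings have a finite second moment. Nor do we know of a determination of
the Goldstone exponent in the whole broken phase.

Several of our ingredients have precedents. Replacing a weak interaction of
long range by a mean field is the Kac limit of Ref.~\cite{LP66}. Biskup and
Chayes \cite{BC} used the infrared bound to control the error of mean field
theory. The smoothing effect of a mean field term on Lee--Yang zeros is
related to free convolution \cite{Biane,Kab}. Hutchcroft \cite{Hut} used
long--range bonds, including a decomposition by scales, to bound critical
exponents in percolation. Here the Lee--Yang theorem is applied at each
scale to the model with that scale removed, which works for a tail too weak
to change the $k^2$ dispersion.

\section{Summary of the results}\label{Sec:sum}

We have shown that the large--$N$ relation between the order parameter and
the pion mass survives at finite $N$ as an inequality. It holds at every
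coupling, and uniformly through the transition. For $\zeta=0$, whenever the
critical exponents exist, it implies that $\delta\le5$, that the order
parameter exponent is at least $1/5$, and that the specific heat exponent
is at most $4/5$. The power of $M_\pi$ in Eq.~(\ref{A}) is then optimal for
every $N\ge2$, because of (B). Of the two approximations compared in
Ref.~\cite{Pet}, it is the large--$N$ one which gives the correct order of
the transition at $N=4$.

The work has some limitations. Statements (A) and (C) hold for arbitrarily
small $\kappa$, but our constants diverge as $\kappa\to0$. We have not
proved them for a purely nearest--neighbour gradient term. The lattice
spacing is kept fixed, as is natural in an effective theory. At $T_c$ we
obtain bounds on the exponents and not their values, and the two thermal
bounds are not expected to be sharp. Finally, the results hold at every
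transition temperature, but we have not shown that there is only one.

\appendix

\section{Two estimates for analytic functions}\label{App:an}

\subsection{The inverse function}

Let $g$ be analytic with $|g|\le4$ for $|w|\le1/2$, and let $g(0)=0$ and
$g'(0)\ge1/12$. Cauchy's estimates give $|g(w)-g'(0)w|\le32|w|^2$ for
$|w|\le1/4$. Put $w_0=1/768$ and $\rho=w_0/24$. For $|t|<\rho$ and
$|w|=w_0$,
\begin{equation}
|g(w)-t-g'(0)w|<\frac{w_0}{12}\le|g'(0)w|~.
\end{equation}
By Rouch\'e's theorem, $g(w)=t$ has exactly one solution in $|w|<w_0$. It
is simple, and therefore analytic in $t$. If $g$ is real on the real axis,
the solution is real for real $t$.

\subsection{The second derivative}

Let $F$ be analytic with $|F|\le1$ for $|x|<4$, and let $|F|\le2^{-n}$ on
$[0,1]$. Its $j$th Taylor coefficient is at most $4^{-j}$ in modulus. The
Taylor polynomial $f$ of degree $n$ therefore satisfies
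$|F-f|+|F''-f''|\le C2^{-n}$ on $[0,1]$, and so $|f|\le C2^{-n}$ there.
Markov's inequality \cite{DL} states that $\max|f'|\le2n^2\max|f|$ on
$[0,1]$. Applying it twice, we get $|F''|\le Cn^42^{-n}$ on $[0,1]$.

\section{The pressure in a strong source}\label{App:cl}

We show that for large $\varepsilon$ the pressure is analytic and bounded
near a given compact interval of $\beta>0$, uniformly in $L$. This is a
standard cluster expansion, which we include for completeness.

Let $v>0$ be the minimum of the classical potential, and put
$w=\varepsilon/v=m^2+\lambda v^2/6$. Then $w\to\infty$ as
$\varepsilon\to\infty$. In terms of $\xi=\Phi-ve_1$, the potential is, up
to a constant,
\begin{equation}
W(\xi)=\frac w2\,\xi^2+\frac\lambda{24}\,(2v\xi_1+\xi^2)^2~.
\end{equation}
We rescale time to $[0,1]$ and put $\xi=\sqrt\beta\,\chi$. The free measure
on the loops $\chi_x$ then no longer depends on $\beta$. The rest of the
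action is
\begin{equation}
\sum_x\Big[\beta\int_0^1W(\sqrt\beta\chi_x)\,d\tau
+\frac{\beta^2\hat J}{2}\|\chi_x\|^2\Big]
-\beta^2\sum_{x<y}J_{xy}\langle\chi_x,\chi_y\rangle~.
\end{equation}
Here $\hat J=\sum_yJ_{xy}\le C$, and the norm and scalar product are those
of $L^2[0,1]$. Let $\nu$ be the normalised one--site measure defined by the
square bracket.

For real $\beta$, the function $\ln\int e^{t\|\chi\|^2}d\nu$ is convex in
$t$ and vanishes at $t=0$. At $t=\beta^2w/4$ it is the logarithm of a ratio
of two one--site partition functions. The numerator is at most that of a
harmonic oscillator of frequency $\sqrt{w/2}$, and so at most one for large
$w$. The denominator is at least $e^{-C\sqrt w}$, as one sees from a
Gaussian trial state with $\langle\xi^2\rangle=w^{-1/2}$. By convexity,
\begin{equation}
\ln\int e^{t\|\chi\|^2}d\nu\le\frac{Ct}{\sqrt w}
\qquad(0\le t\le\beta^2w/4)~.
\end{equation}
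Given $t$, we choose $\varepsilon_1$ so that the integral is at most two
for $\varepsilon\ge\varepsilon_1$. For $\beta$ near the real interval, the
quartic term has a coefficient with positive real part. By dominated
convergence and compactness, there is then a complex neighbourhood of the
interval on which the one--site partition function has a bounded analytic
logarithm, and
\begin{equation}
\int e^{t\|\chi\|^2}|d\nu|\le3
\qquad(\varepsilon_1\le\varepsilon\le\varepsilon_1+2)~.
\label{mom}
\end{equation}

Expanding the pair interaction gives a gas of disjoint sets $X$ of sites,
with $|X|\ge2$ and activities $\varrho(X)$. Let $\Gamma$ be an upper bound
for $|\beta|^2\hat J$ within unit distance of the interval. The interaction
inside $X$ is at most $\Gamma\sum_x\|\chi_x\|^2$ in modulus, also when its
bonds are weakened. The tree graph identity \cite{Bry} therefore gives
\begin{equation}
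|\varrho(X)|\le\sum_{\mathcal T}\prod_{xy\in\mathcal T}|\beta|^2J_{xy}
\prod_{x\in X}\int\|\chi\|^{d_x}e^{\Gamma\|\chi\|^2}|d\nu|~,
\end{equation}
where $\mathcal T$ runs over the trees on $X$, and $d_x$ is the degree of
$x$ in $\mathcal T$.

Let $\eta>0$ be small, and take $t=\Gamma+\eta^{-2}$ in Eq.~(\ref{mom}).
Since $a^d\le(d-1)!\,e^{1+a^2}$ for $a\ge0$, each integral is at most
$9\,(d_x-1)!\,\eta^{d_x}$. On $n$ labelled points there are
$(n-2)!/\prod_x(d_x-1)!$ trees with given degrees, and at most $4^n$ degree
sequences. Hence
\begin{equation}
\sum_{X\ni0}|\varrho(X)|\,e^{|X|}
\le\sum_{n\ge2}(36e)^n(\Gamma\eta^2)^{n-1}\le1
\end{equation}
for small $\eta$. This is the Koteck\'y--Preiss condition \cite{KoP}. It
implies that the logarithm of the partition function of the gas is analytic
in $\beta$ and bounded by $CV$. Thus $p_L$ is analytic and bounded
uniformly in $L$. By Vitali's theorem, so is $p$.

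\begin{thebibliography}{99}
\bibitem{Pet} N.~Petropoulos, \emph{Linear sigma model at finite
temperature}, arXiv:hep-ph/0402136; J. Phys. G \textbf{25}, 2225 (1999).
\bibitem{CJT} J.~M. Cornwall, R.~Jackiw and E.~Tomboulis, Phys. Rev. D
\textbf{10}, 2428 (1974).
\bibitem{Sak} J.~Sak, Phys. Rev. B \textbf{8}, 281 (1973).
\bibitem{Liu} D.-Z. Liu, \emph{Lee--Yang circle theorem for the $O(D)$
model}, arXiv:2612.44175.
\bibitem{Sun} Y.~Sun, \emph{A multicomponent Lee--Yang theorem},
arXiv:2612.50609.
\bibitem{Koz} Yu.~Kozitsky, \emph{The Lee--Yang property of isotropic
vector ferromagnets and lattice fields}, arXiv:2603.18675, and references
therein.
\bibitem{Simon} B.~Simon, \emph{Functional Integration and Quantum Physics}
(Academic Press, 1979).
\bibitem{FSS} J.~Fr\"ohlich, B.~Simon and T.~Spencer, Commun. Math. Phys.
\textbf{50}, 79 (1976).
\bibitem{FILS} J.~Fr\"ohlich, R.~Israel, E.~H. Lieb and B.~Simon, Commun.
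Math. Phys. \textbf{62}, 1 (1978).
\bibitem{DLP} W.~Driessler, L.~Landau and J.~F. Perez, J. Stat. Phys.
\textbf{20}, 123 (1979).
\bibitem{KKK} A.~Kargol, Yu.~Kondratiev and Yu.~Kozitsky, arXiv:0710.2303.
\bibitem{PK} L.~A. Pastur and B.~A. Khoruzhenko, Theor. Math. Phys.
\textbf{73}, 1094 (1987).
\bibitem{KP} Yu.~Kozitsky and T.~Pasurek, arXiv:math-ph/0509036,
Theorem~3.4; arXiv:math-ph/0609045.
\bibitem{MW} N.~D. Mermin and H.~Wagner, Phys. Rev. Lett. \textbf{17}, 1133
(1966).
\bibitem{LP68} J.~L. Lebowitz and O.~Penrose, Commun. Math. Phys.
\textbf{11}, 99 (1968).
\bibitem{DL} R.~A. DeVore and G.~G. Lorentz, \emph{Constructive
Approximation} (Springer, 1993).
\bibitem{BG} G.~Baym and G.~Grinstein, Phys. Rev. D \textbf{15}, 2897
(1977).
\bibitem{BM} J.~Baacke and S.~Michalski, arXiv:hep-ph/0210060.
\bibitem{MRS} G.~Mark\'o, U.~Reinosa and Zs.~Sz\'ep, arXiv:1205.5356;
arXiv:1303.0230.
\bibitem{IRK} Yu.~B. Ivanov, F.~Riek and J.~Knoll, Phys. Rev. D
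\textbf{71}, 105016 (2005).
\bibitem{PT} A.~Pilaftsis and D.~Teresi, Nucl. Phys. B \textbf{874}, 594
(2013).
\bibitem{PW} R.~D. Pisarski and F.~Wilczek, Phys. Rev. D \textbf{29}, 338
(1984).
\bibitem{RW} K.~Rajagopal and F.~Wilczek, Nucl. Phys. B \textbf{399}, 395
(1993).
\bibitem{EV} J.~Engels and O.~Vogt, arXiv:0911.1939.
\bibitem{PP} A.~Z. Patashinskii and V.~L. Pokrovskii, Sov. Phys. JETP
\textbf{37}, 733 (1973).
\bibitem{WZ} D.~J. Wallace and R.~K.~P. Zia, Phys. Rev. B \textbf{12}, 5340
(1975).
\bibitem{ADS} M.~Aizenman, H.~Duminil-Copin and V.~Sidoravicius, Commun.
Math. Phys. \textbf{334}, 719 (2015).
\bibitem{arm} \emph{Polynomial one-arm decay for the critical Ising model
in dimension three}, arXiv:2612.12311.
\bibitem{LMX} X.~Li, W.~Mei and A.~Xia, \emph{Scaling relations for the
three-dimensional Ising model}, arXiv:2612.27027.
\bibitem{LP75} J.~L. Lebowitz and O.~Penrose, Phys. Rev. Lett. \textbf{35},
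549 (1975).
\bibitem{DN} F.~Dunlop and C.~M. Newman, Commun. Math. Phys. \textbf{44},
223 (1975).
\bibitem{LP66} J.~L. Lebowitz and O.~Penrose, J. Math. Phys. \textbf{7}, 98
(1966).
\bibitem{BC} M.~Biskup and L.~Chayes, Commun. Math. Phys. \textbf{238}, 53
(2003).
\bibitem{Biane} P.~Biane, Indiana Univ. Math. J. \textbf{46}, 705 (1997).
\bibitem{Kab} Z.~Kabluchko, \emph{Lee--Yang zeroes of the Curie--Weiss
ferromagnet, unitary Hermite polynomials, and the backward heat flow},
arXiv:2203.05533.
\bibitem{Hut} T.~Hutchcroft, arXiv:2008.11197; arXiv:2202.07634.
\bibitem{Bry} D.~C. Brydges, \emph{A short course on cluster expansions},
Les Houches Session XLIII (North--Holland, 1986).
\bibitem{KoP} R.~Koteck\'y and D.~Preiss, Commun. Math. Phys. \textbf{103},
491 (1986).
\end{thebibliography}

\end{document}
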